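\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\E{\mathbf E}\def\P{\mathbf P}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\CP{\mathbb{CP}}
\def\dif{\mathrm d}\def\tr{\mathrm{Tr}}\def\cov{\mathrm{cov}}
\def\Re{\mathrm{Re}\,}\def\Im{\mathrm{Im}\,}
\def\cS{\mathcal S}\def\cE{\mathcal E}\def\cA{\mathcal A}
\def\cD{\mathcal D}\def\cR{\mathcal R}\def\cG{\mathcal G}
\def\eps{\varepsilon}\def\p{\partial}
\def\<{\langle}\def\>{\rangle}

\begin{document}
\title{Theta dependence and spontaneous CP violation in the lattice $\CP^{N-1}$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

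\begin{abstract}
We study the two-dimensional lattice $\CP^{N-1}$ model with a vacuum angle $\theta$, at an arbitrary inverse 't~Hooft coupling $\beta>0$. We prove the large $N$ formula of D'Adda--L\"uscher--Di Vecchia and Witten: $N$ times the infinite volume vacuum energy converges to $\frac\chi2\min_k(\theta-2\pi k)^2$, with an explicit $\chi$. We then prove that for every finite $N\ge N_1(\beta)$ there is a first order transition at $\theta=\pi$. The vacuum energy has a kink there, and the CP-odd topological charge density has long range order.

We condition on the gauge field and establish a Bakry--\'Emery estimate for the spins, uniformly in the gauge field and at every $\beta$. The resulting conditional mass gap controls the induced gauge action. The complex weight is then handled by Poisson summation on blocks of side of order $\sqrt N$, and by a Peierls argument for complex measures.
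\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

The Euclidean $\CP^{N-1}$ model on $\R^2$ with vacuum angle $\theta$ is formally given by the complex weight
\begin{equation}\label{e:formal}
\exp\Big(-N\beta\int_{\R^2}|(\dif+iA)z|^2+\frac{i\theta}{2\pi}\int_{\R^2}\dif A\Big)\,\dif z\,\dif A .
\end{equation}
Here $z$ takes values in the unit sphere of $\C^N$, and $A$ is a $U(1)$ gauge field with no kinetic term. Complex conjugation $(z,A)\mapsto(\bar z,-A)$, called CP below, reverses the sign of the topological charge $\frac1{2\pi}\int\dif A$. The charge is an integer, so CP is a symmetry at $\theta=0$ and at $\theta=\pi$.

The model is a standard two-dimensional test case for Yang--Mills theory. It is asymptotically free, it has instantons, and it has a formal $1/N$ expansion. From that expansion, D'Adda, L\"uscher and Di Vecchia \cite{DLD,Lus} and Witten \cite{Wit79,Wit80} drew the following picture. The field $z$ acquires a mass $m$, its fluctuations generate a Maxwell term for $A$, and the vacuum energy density is
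\begin{equation}\label{e:witten}
\cE_N(\theta)\approx\frac{3m^2}{2\pi N}\min_{k\in\Z}(\theta-2\pi k)^2 .
\end{equation}
The $\theta$ dependence is thus of order $1/N$, whereas a dilute instanton gas would give $e^{-cN}$. Two branches cross at $\theta=\pi$, which suggests that CP is spontaneously broken there, a phenomenon named after Dashen \cite{Das}. It is conjectured that this first order transition occurs at finite $N$, in fact for all $N>2$; see \cite{Sei,Aff} and \cite[Section~8.5]{VP}. The sign problem makes the question hard even numerically.

In this paper we consider the usual lattice version of \eqref{e:formal}. Postponing details to Section~\ref{sec:not}, on the torus $\Lambda=(\Z/L\Z)^2$ it is built from the probability measure
\begin{equation}\label{e:mu}
\dif\mu(z,A)\propto\exp\Big(2N\beta\sum_{e=(x,y)}\Re\big(e^{iA_e}z_x^*z_y\big)\Big)\prod_x\dif z_x\prod_e\dif A_e
\end{equation}
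and the topological charge $Q=\frac1{2\pi}\sum_pF_p$, where $F_p\in(-\pi,\pi]$ is the flux through the plaquette $p$. Writing $\E$ for the expectation under $\mu$, we set
\begin{equation}\label{e:energy}
Z_L(\theta)=\E\,e^{i\theta Q},\qquad \cE_N(\theta)=-\lim_{L\to\infty}L^{-2}\log Z_L(\theta).
\end{equation}
The limit exists along even $L$ (Lemma~\ref{lem:limit}). Our goals, for every $\beta>0$, are

(1) to identify the large $N$ limit of $N\cE_N(\theta)$;

(2) to prove the transition at $\theta=\pi$ for large but finite $N$.

The starting point is an idea of Shen, Zhu and Zhu \cite{SZZ}, developed for lattice Yang--Mills--Higgs measures. One disintegrates
\begin{equation}\label{e:disint}
\dif\mu(z,A)=\dif\mu_A(z)\,\dif\nu(A),\qquad \dif\nu(A)\propto e^{-V(A)}\dif A ,
\end{equation}
proves a mass gap for $\mu_A$ uniformly in $A$ from the Bakry--\'Emery condition, and uses this gap to control the nonlocal potential $V$. The idea suits \eqref{e:energy} because $Q$ depends on $A$ alone. All the work on the spins therefore takes place under a positive measure.

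\subsection{Main results}

Let $\hat k^2=4-2\cos k_1-2\cos k_2$. Define $m>0$, $\Pi_0$ and $\chi$ by
\begin{equation}\label{e:const}
\int\frac{\dif k}{(2\pi)^2}\frac1{m^2+\hat k^2}=\beta,\qquad
\Pi_0=\frac13\int\frac{\dif k}{(2\pi)^2}\frac{\cos k_1\cos k_2}{(m^2+\hat k^2)^2},\qquad
\chi=\frac1{4\pi^2\Pi_0},
\end{equation}
with integrals over $[-\pi,\pi]^2$. The first equation has a unique solution for every $\beta>0$, and $\Pi_0>0$ by Lemma~\ref{lem:Pi}.

\begin{theorem}[Theta dependence]\label{main1}
For every $\beta>0$ and $\theta\in\R$,
\[
\lim_{N\to\infty}N\,\cE_N(\theta)=\frac\chi2\,\min_{k\in\Z}(\theta-2\pi k)^2 .
\]
\end{theorem}

As $\beta\to\infty$ one has $m\to0$ and $\Pi_0\sim1/(12\pi m^2)$. Hence $\chi\sim3m^2/\pi$, and we recover \eqref{e:witten} together with its constant.

A kink in the limit says nothing about a kink at finite $N$. That is the subject of the second theorem. Write $\<X\>=\E[Xe^{i\pi Q}]/Z_L(\pi)$. For a set $\cA$ of plaquettes write $\Phi_\cA=\sum_{p\in\cA}F_p$. This is a gauge invariant, CP-odd observable.

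\begin{theorem}[First order transition at $\theta=\pi$]\label{main2}
For every $\beta>0$ there are $N_1,c,t_0>0$ such that the following holds for all $N\ge N_1$.

(1) The vacuum energy $\cE_N(\pi)$ is finite, and
\[
\cE_N(\pi+t)\le\cE_N(\pi)-\frac cN|t|\qquad\text{for }|t|\le t_0 .
\]
In particular $\cE_N$ is not differentiable at $\pi$.

(2) There is an integer $R$ of order $\sqrt N$ with this property. Let $L=j!$ with $j$ large, and tile $\Lambda$ by $R\times R$ blocks. Then for any two distinct blocks $B,B'$ in the same row, however far apart,
\[
\<i\Phi_B\>=0,\qquad \<i\Phi_B\cdot i\Phi_{B'}\>\ge c .
\]
\end{theorem}

The factor $i$ is the usual one: the electric field is $i$ times the Euclidean flux. We also obtain an area law for the Wilson loops $e^{iq\Phi_\cA}$ of fractional charge $q$, with a rate of the predicted size.

\begin{corollary}\label{cor:area}
For every $q\in\R$ and every rectangle $\cA$, one has $\limsup_{L\to\infty}|\E\,e^{iq\Phi_\cA}|\le e^{-\cE_N(2\pi q)|\cA|}$. Here $N\cE_N(2\pi q)\to\mathrm{dist}(q,\Z)^2/(2\Pi_0)$ as $N\to\infty$.
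\end{corollary}

\begin{remark}
The coupling may be arbitrarily weak, but $N_1$ depends on $\beta$, as in Kupiainen's theorem for the $O(N)$ model \cite{Kup}. We do not treat a fixed $N$ at all couplings, nor the continuum limit at fixed $N$. We also do not prove that $\cE_N$ is smooth away from $\pi+2\pi\Z$.
\end{remark}

We now describe the proofs. In \cite{SZZ} the convexity of the matter action comes from a Higgs mass. Here there is no bare mass, and for large $\beta$ the Bakry--\'Emery condition fails. However, the Bakry--\'Emery tensor of $\mu_A$ equals $2NH(z)-2$, where $H(z)$ is a magnetic Schr\"odinger operator whose potential depends on the spins. Integration by parts shows that the Gram matrix of the spins is approximately inverse to $H(z)$. That matrix has unit diagonal, and in two dimensions this forces $H(z)$ to have a gap, up to errors which the Bochner formula absorbs. Thus
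\[
\left.\begin{aligned}
\text{integration by parts for }\mu_A\ (\text{Lemma~\ref{lem:ibp}})&\\
\text{points of $\Z^2$ have zero capacity (Lemma~\ref{lem:H})}&
\end{aligned}\right\}
\Longrightarrow\text{mass gap for }\mu_A
\Longrightarrow\mathrm{Hess}\,V\approx N\times\text{Maxwell}.
\]

The next difficulty is that $Z_L(\theta)$ is exponentially small in the volume, so an approximation of $\nu$ cannot simply be inserted in \eqref{e:energy}. We condition on a grid of spacing of order $\sqrt N$. On this scale it costs an action of order one to spread one unit of topological charge over a cell. The conditional law of the charge is therefore close to a mixture of discrete Gaussians, and Poisson summation produces the branches $k\in\Z$. Reflection positivity supplies the matching lower bound on $Z_L(\theta)$. At $\theta=\pi$ two branches dominate, and we construct a block observable $\sigma_B$ which tells them apart:
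\[
\left.\begin{aligned}
\text{lower bound on }Z_L\ (\text{Proposition~\ref{pr:lower}})&\\
\text{block estimate (Proposition~\ref{pr:block})}&\\
\text{Peierls argument for }\sigma_B\ (\text{Lemma~\ref{lem:peierls}})&
\end{aligned}\right\}
\Longrightarrow\text{long range order of }i\Phi_B\Longrightarrow\text{kink of }\cE_N .
\]

\subsection{Related results, literature, and discussions}

\subsubsection{The transition at $\theta=\pi$}
The closest earlier result is Seiberg's \cite{Sei}, which exhibits the transition in this lattice model at strong coupling, by an expansion around the solvable point $\beta=0$. Plefka and Samuel \cite{PS} carried the expansion to high order. At weak coupling the evidence has been formal or numerical, and partly contradictory. Olejn\'{\i}k and Schierholz \cite{OS} reported a transition at small $\theta$ for $N=4$. Simulations of spin ladders \cite{BPRW} support a first order transition at $\pi$ for $N\ge3$. See \cite{VP} for a review and \cite{GKKS} for anomaly arguments. We know of no earlier proof of \eqref{e:witten}, and of no proof of the transition outside the strong coupling regime.

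\subsubsection{Related rigorous results}
Brydges, Fr\"ohlich and Seiler \cite{BFS} studied diamagnetic inequalities and $\theta$-vacua for abelian Higgs models with a bare Maxwell term. The Hamiltonian analogue of the transition is dimerization in $SU(N)$-invariant chains, proved for particular chains in \cite{NU,ADW}. For the $O(N)$ model, Kupiainen \cite{Kup} proved a mass gap for $N\ge N_0(\beta)$. Exponential decay is now known for all $N\ge3$ and all $\beta$ \cite{OAI,DHY}; see also \cite{DS} for the linear sigma model at large $N$. These works concern ferromagnets. We need arbitrary $U(1)$ backgrounds, arbitrary boundary spins, and covariances of the sharp order $1/N$, so we prove the required estimate directly.

\subsubsection{Borrowed tools}
Besides \eqref{e:disint} and the use of a conditional mass gap, we follow \cite{SZZ} in taking a priori bounds on the matter field from the invariance of $\mu_A$ under its Langevin dynamics. We use the Bakry--\'Emery tensor \cite{BE} through the Helffer--Sj\"ostrand formula \cite{HS}, together with IMS localization and Combes--Thomas weights. The combination of chessboard estimates with a Peierls argument goes back to \cite{FL,FILS}. The expansion of likelihood ratios in Section~\ref{sec:block} is modelled on Le Cam's local asymptotic normality.

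\medskip
{\bf Structure of the paper.} Section~\ref{sec:not} fixes notation. Section~\ref{sec:gap} proves the conditional mass gap. Section~\ref{sec:V} analyses $V$ and bounds $Z_L(\theta)$ from below. Section~\ref{sec:block} proves the block estimate, Theorem~\ref{main1} and Corollary~\ref{cor:area}. Section~\ref{sec:pi} proves Theorem~\ref{main2}.

\section{Notation and definitions}\label{sec:not}

\subsection{The lattice model}

Let $\Lambda=(\Z/L\Z)^2$ with $L\ge4$ even. Each site carries a unit vector $z_x\in\C^N$. Each oriented edge carries $A_{xy}=-A_{yx}\in\R/2\pi\Z$. The measures $\dif z_x$ and $\dif A_e$ in \eqref{e:mu} are uniform probability measures, and sums over $e$ count each edge once. We write $(\dif A)_p$ for the counterclockwise sum of $A$ around $p$, and $\dif^*$ for the adjoint of $\dif$. The flux $F_p$ is the representative of $(\dif A)_p$ in $(-\pi,\pi]$, so that $Q\in\Z$. Distances between sites, edges and plaquettes are denoted by $|\cdot-\cdot|$.

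\subsection{Reflection positivity}

Let $r$ be the reflection of $\Lambda$ in a pair of opposite lattice lines. Put $(rA)_{xy}=A_{rx,ry}$ and $(\Theta X)(A)=\overline{X(rA)}$. Since $r$ reverses orientation, almost surely
\begin{equation}\label{e:Theta}
\Theta F_p=-F_{rp},\qquad \Theta e^{iqF_p}=e^{iqF_{rp}}\quad(q\in\R).
\end{equation}
Given the spins and links on the two lines, the two halves of $\Lambda$ are independent and are mirror images of each other in law. Hence $\E[X\,\Theta X]\ge0$ whenever $X$ depends on one half.

This gives the chessboard estimate \cite[Theorem~4.1]{FILS}, which we use in the following form. Tile $\Lambda$ by $n$ translates of an $a\times b$ rectangle, where $2a$ and $2b$ divide $L$. If $X$ is a bounded complex function of the fluxes in one tile, let $X^{T}$ be its image in the tile $T$ under successive maps $\Theta$. Then $\E\prod_TX^T\ge0$. If $X_T$ is such a function of the tile $T$, for each $T$, then
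\begin{equation}\label{e:chess}
\Big|\E\prod_TX_T\Big|\le\prod_T\Big(\E\prod_{T'}X_T^{T'}\Big)^{1/n}.
\end{equation}
Taking plaquettes as tiles, we get $Z_L\ge0$ and, for every set $\cA$ of plaquettes,
\begin{equation}\label{e:chessq}
\big|\E[e^{i\theta Q}e^{i\delta\Phi_\cA}]\big|\le Z_L(\theta+2\pi\delta)^{|\cA|/L^2}\,Z_L(\theta)^{1-|\cA|/L^2}.
\end{equation}

\begin{lemma}\label{lem:limit}
The limit in \eqref{e:energy} exists in $[0,\infty]$. It is even and $2\pi$-periodic in $\theta$.
\end{lemma}
\begin{proof}
Let $\widehat Z_{L,M}(\theta)$ be the unnormalized partition function of the $L\times M$ torus. It equals $\tr\,\mathcal T^M$, where $\mathcal T$ is the symmetrized transfer operator between consecutive rows of spins and horizontal links. The kernel of $\mathcal T$ is bounded, and it is Hermitian by \eqref{e:Theta}. So for even $M$, $\widehat Z_{L,M}^{1/M}$ is the $\ell^M$ norm of the eigenvalues, which is non-increasing in $M$. The same holds in $L$. Therefore $\widehat Z_{L,L}(\theta)^{1/L^2}$ converges. At $\theta=0$ the limit is at least $1$ by Jensen's inequality. Evenness follows from CP, and periodicity from $Q\in\Z$.
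\end{proof}

\subsection{The one-loop kernels}

Put $\lambda_*=\beta(4+m^2)$. Let $J^0$ be $\beta$ times the adjacency matrix, and let $G=(\lambda_*-J^0)^{-1}$. The entries of $G$ decay exponentially, and on $\Z^2$ one has $G_{xx}=1$ by \eqref{e:const}.

Give a rooted, oriented, closed walk $\omega$ of length $|\omega|\geq 2$ the weight $w(\omega)=(4+m^2)^{-|\omega|}/|\omega|$. Let $I_e(\omega)$ be the signed number of its passages through $e$. If $J_{xy}=\beta e^{iA_{xy}}$ for neighbours $x,y$ and $J_{xy}=0$ otherwise, then on $\Lambda$
\begin{equation}\label{e:logdet}
\log\det(\lambda_*-J)-\log\det(\lambda_*-J^0)=\sum_\omega w(\omega)\big(1-\cos\<I(\omega),A\>\big).
\end{equation}
On $\Z^2$, let $n_p(\omega)$ be the winding number of $\omega$ around $p$, so that $I=\dif^*n$. Define
\[
K(e,e')=\sum_\omega w(\omega)I_e(\omega)I_{e'}(\omega),\qquad \Pi(p-p')=\sum_\omega w(\omega)n_p(\omega)n_{p'}(\omega).
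\]
Both kernels decay exponentially, and $K=\dif^*\Pi\dif$. Write $J^0_e$ and $J^0_{ee}$ for the first and second derivatives of $J$ in $A_e$ at $A=0$. Differentiating \eqref{e:logdet} twice gives
\begin{equation}\label{e:K}
K(e,e')=-\delta_{ee'}\tr(J^0_{ee}G)-\tr(J^0_eGJ^0_{e'}G).
\end{equation}

\begin{lemma}\label{lem:Pi}
The Fourier transform of $\Pi$ satisfies $\widehat\Pi(k)\ge2(4+m^2)^{-4}$ and $\widehat\Pi(0)=\Pi_0$.
\end{lemma}
\begin{proof}
By translation invariance, $\widehat\Pi(k)=\sum w(\omega)|\sum_pn_p(\omega)e^{ik\cdot p}|^2$, summed over walks rooted at the origin. The eight walks around a single plaquette give the lower bound.

At $k=0$ we need the second moment of the signed area, which is classical \cite{MN}. A closed walk with steps $s_1,\dots,s_n$ has signed area $\frac12\sum_{i<j}X_{ij}$, where $X_{ij}=s_i\wedge s_j$. Sum over the closed walks of length $n$ and use exchangeability of the steps. Products $X_{ij}X_{kl}$ with four distinct indices cancel. Since $\sum_jX_{1j}=0$, we have $(n-2)\sum X_{12}X_{13}=-\sum X_{12}^2$. The sum of the squared areas is therefore
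\begin{align*}
\frac14\Big[\binom n2\sum X_{12}^2+2\binom n3\sum X_{12}X_{13}\Big]
&=\frac{n(n-1)}{24}\sum X_{12}^2\\
&=\frac{n(n-1)}{3}\int\frac{\dif k}{(2\pi)^2}\cos k_1\cos k_2\,(4-\hat k^2)^{n-2}.
\end{align*}
Multiplying by $(4+m^2)^{-n}/n$ and summing over $n$ gives $\Pi_0$.
\end{proof}

{\bf Notations.} From now on $N\ge N_0(\beta)$ is large and $L\ge N$. The positive constants $c,C$ depend only on $\beta$ and may change from line to line. The kernels on $\Lambda$ and on $\Z^2$ differ by $O(e^{-cL})$. Such errors are smaller than all the others below, and we absorb them without comment.

\section{Mass gap for the conditional measure}\label{sec:gap}

Call a Hermitian matrix $J$ on $\Lambda$ \emph{admissible} if $|J_{xy}|\le\beta$ for neighbours $x,y$ and $J_{xy}=0$ otherwise. Let $D\subset\Lambda$, and fix arbitrary unit spins outside $D$. In this section $\E$, $\cov$ and the $L^2$ norm $\|\cdot\|$ refer to
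\[
\dif\mu_J\propto e^{\cS}\prod_{x\in D}\dif z_x,\qquad
\cS=N\sum_{x,y}J_{xy}z_x^*z_y=N\,\tr(J\Gamma),\qquad \Gamma_{xy}=z_y^*z_x .
\]
The measure $\mu_A$ is the case $D=\Lambda$, $J_{xy}=\beta e^{iA_{xy}}$. All constants are uniform in $J$, $D$ and the fixed spins. Define
\[
\lambda_x=1+\Re z_x^*(Jz)_x,\qquad H=\mathrm{diag}(\lambda)-J,\qquad \Xi=H\Gamma-1 .
\]
Thus $\Xi_{xy}=z_y^*(Hz)_x-\delta_{xy}$ and $\Re\Xi_{xx}=0$. We view $\C^N$ as a real Euclidean space, and write $\nabla_x$ for the spherical gradient in $z_x$.

The first lemma says that $\Xi$ is small, even under a weight $g^2$.

\begin{lemma}\label{lem:ibp}
Let $x\in D$ and $y\in\Lambda$. Let $\zeta=iz_y$, or let $\zeta=z_y$ with $y\ne x$. For real Lipschitz $g$,
\begin{equation}\label{e:ibp}
2N\,\E\big[g\,\Re\zeta^*(Hz)_x\big]=\E\big[\<\nabla_xg,\zeta\>+g\,\Re z_x^*\zeta\big].
\end{equation}
Consequently $|\E\,\Xi_{xy}|\le C/N$ and
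\begin{equation}\label{e:Xi}
\E\big[|\Xi_{xy}|^2g^2\big]\le\frac CN\E g^2+\frac C{N^2}\E|\nabla_xg|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Consider the vector field $\zeta-(\Re z_x^*\zeta)z_x$ on the sphere at $x$. Its divergence is $-(2N-1)\Re z_x^*\zeta$. This includes the case $\zeta=iz_x$, where both sides vanish. The derivative of $\cS$ along the field is
\[
2N\,\Re\zeta^*(Jz)_x-2N(\lambda_x-1)\Re z_x^*\zeta .
\]
The sum of the divergence and this derivative is $-2N\Re\zeta^*(Hz)_x+\Re z_x^*\zeta$, which gives \eqref{e:ibp}.

The function $X=\Re\zeta^*(Hz)_x$ is $\Im\Xi_{xy}$ or $\Re\Xi_{xy}$. It is bounded by $C$, and so is its gradient. Taking $g=1$ bounds the mean. Replacing $g$ by $Xg^2$ gives
\[
2N\,\E X^2g^2\le C\,\E g^2+2\,\E|X||g||\nabla_xg| ,
\]
and \eqref{e:Xi} follows from Young's inequality.
\end{proof}

The next lemma is deterministic.

\begin{lemma}\label{lem:H}
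There are $\gamma,\rho,C>0$ such that for every configuration $z$ and every $\psi:\Lambda\to\C$ supported in $D$,
\begin{equation}\label{e:H}
\<\psi,H\psi\>\ge2\gamma\sum_x|\psi_x|^2-C\sum_x\varpi_x|\psi_x|^2,
\qquad
\varpi_x=\sum_{\substack{u\in D,\ y\in\Lambda\\ |u-x|,|y-x|\le\rho}}|\Xi_{uy}| .
\end{equation}
\end{lemma}
\begin{proof}
Put $v=\sum_x\bar\psi_x(Hz)_x=\sum_y\overline{(H\psi)_y}\,z_y\in\C^N$. By the definition of $\Xi$,
\[
z_y^*v=\bar\psi_y+\sum_x\bar\psi_x\Xi_{xy},\qquad
|v|^2=\sum_y(H\psi)_y\,z_y^*v=\<\psi,H\psi\>+\sum_{x,y}(H\psi)_y\bar\psi_x\Xi_{xy}.
\]
Now $|z_u^*v|\le|v|$, and $H$ and $\Xi$ have bounded entries. Hence, for every $u$,
\begin{equation}\label{e:point}
\<\psi,H\psi\>\ge|\psi_u|^2-C\|\psi\|_{\ell^1}^2\max|\Xi_{xy}| ,
\end{equation}
where the maximum is over $x\in\mathrm{supp}\,\psi$ and $y$ within distance $1$ of $\mathrm{supp}\,\psi$.

Since $\Z^2$ is recurrent, there is a finitely supported $\varphi:\Z^2\to[0,1]$ with $\varphi(0)=1$ and $\beta\sum_e|\nabla_e\varphi|^2\le\frac12$. Let $\rho$ be one more than the diameter of its support, and put $\psi^u=\varphi(\cdot-u)\psi$. We use the identity
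\[
\sum_u\varphi(x-u)\varphi(y-u)=\|\varphi\|_{\ell^2}^2-\tfrac12\sum_u\big(\varphi(x-u)-\varphi(y-u)\big)^2 .
\]
It gives
\[
\|\varphi\|_{\ell^2}^2\<\psi,H\psi\>\ge\sum_u\<\psi^u,H\psi^u\>-\tfrac12\|\psi\|_{\ell^2}^2 .
\]
Apply \eqref{e:point} to $\psi^u$ at the site $u$, and sum over $u$. This yields \eqref{e:H} with $4\gamma=\|\varphi\|_{\ell^2}^{-2}$.
\end{proof}

\begin{proposition}\label{pr:gap}
For $N\ge N_0(\beta)$ one has $\E H\ge\gamma$ on $\ell^2(D)$. Moreover, for smooth $f,g$,
\begin{equation}\label{e:gap}
|\cov(f,g)|\le\frac CN\sum_{x,y\in D}e^{-c|x-y|}\,\|\nabla_xf\|\,\|\nabla_yg\| .
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{e:Xi}, $\E\varpi_x\le CN^{-1/2}$. Taking expectations in \eqref{e:H} proves the first claim.

Let $\mathcal L=\Delta+\<\nabla\cS,\nabla\>$ be the Langevin generator of $\mu_J$. On vector fields let
\[
\mathcal W=\nabla^*\nabla+\mathrm{Ric}-\mathrm{Hess}\,\cS ,
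\]
with the adjoint taken in $L^2(\mu_J)$. Bochner's formula reads $\nabla\mathcal L=-\mathcal W\nabla$. If $\mathcal W$ is strictly positive, it gives the Helffer--Sj\"ostrand formula $\cov(f,g)=\E\<\nabla f,\mathcal W^{-1}\nabla g\>$.

The sphere has Ricci curvature $2N-2$. Differentiating $\cS$ twice along geodesics, we find for a tangent vector $v=(v_x)_{x\in D}$
\[
(\mathrm{Ric}-\mathrm{Hess}\,\cS)(v,v)=(2N-2)|v|^2-2N\<v,Jv\>+2N\sum_x(\lambda_x-1)|v_x|^2=2N\<v,Hv\>-2|v|^2 .
\]
Let $v$ be a vector field, and apply \eqref{e:H} to each of its $N$ complex components. To bound the error, use \eqref{e:Xi} with $g=|v_x|$, noting that $|\nabla|v_x||\le|\nabla v_x|$:
\[
N\,\E\big[\varpi_x|v_x|^2\big]\le N\|v_x\|\big(\E\,\varpi_x^2|v_x|^2\big)^{1/2}\le C\sqrt N\|v_x\|^2+C\|v_x\|\,\|\nabla v_x\| .
\]
The last term is absorbed by $\|\nabla v\|^2=\sum_x\|\nabla v_x\|^2$, at the cost of $C\|v_x\|^2$. Therefore
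\[
\E\<v,\mathcal Wv\>\ge(4\gamma N-C\sqrt N)\|v\|^2\ge3\gamma N\|v\|^2 .
\]

Fix $y\in D$. Let $v$ solve $\mathcal Wv=\nabla_yg$, where the right side has only a $y$-component. Let $\mathsf w$ multiply the $x$-component of a vector field by $e^{c|x-y|}$. The only part of $\mathcal W$ that does not commute with $\mathsf w$ is the term containing $J$. For $c$ small,
\[
\|\nabla_yg\|\,\|\mathsf wv\|\ge\E\<\mathsf w^2v,\mathcal Wv\>\ge(3\gamma-Cc)N\|\mathsf wv\|^2\ge\gamma N\|\mathsf wv\|^2 .
\]
Thus $\|v_x\|\le(\gamma N)^{-1}e^{-c|x-y|}\|\nabla_yg\|$. Summing over $y$ gives \eqref{e:gap}.
\end{proof}

Admissible matrices form a convex set. Along the segment from $J$ to $J'$, the derivative of $\E\Gamma_{xy}$ is $N\cov(\Gamma_{xy},\tr((J'-J)\Gamma))$. Hence \eqref{e:gap} gives the locality estimate
\begin{equation}\label{e:local}
|\E_J\Gamma_{xy}-\E_{J'}\Gamma_{xy}|\le C\sum_{e=(u,u')}e^{-c\,\mathrm{dist}(e,\{x,y\})}\,|J_{uu'}-J'_{uu'}| .
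\end{equation}
We often combine it with gauge covariance. If $\alpha:\Lambda\to\R$ is supported in $D$, replacing $J_{xy}$ by $e^{i\alpha_x}J_{xy}e^{-i\alpha_y}$ amounts to the change of variables $z_x\mapsto e^{i\alpha_x}z_x$.

\section{The effective gauge action}\label{sec:V}

\subsection{The Hessian}

In this subsection $D=\Lambda$, expectations refer to $\mu_J$, and $J_{xy}=b_{xy}e^{iA_{xy}}$ with $0\le b_{xy}\le\beta$. Put
\[
V(A)=-\log\int e^{\cS}\prod_x\dif z_x,\qquad \p_e=\p/\p A_e,\qquad j_e=\tr(\p_eJ\,\Gamma).
\]
The function $V$ is even and gauge invariant, and
\begin{equation}\label{e:dV}
\p_eV=-N\E j_e,\qquad \p_e\p_{e'}V=-N\delta_{ee'}\E\,\tr(\p_e^2J\,\Gamma)-N^2\cov(j_e,j_{e'}).
\end{equation}
In particular, by \eqref{e:gap},
\begin{equation}\label{e:hessbound}
|\p_e\p_{e'}V|\le CNe^{-c|e-e'|}.
\end{equation}

Fix $c_1>0$ much smaller than the decay rates in \eqref{e:gap} and \eqref{e:local} and the decay rate of $G$. We measure the distance from $J$ to $J^0$ near $x$ by
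\[
\eps_x=N^{-1/2}+\sum_{e=(u,u')}e^{-c_1|e-x|}\,|J_{uu'}-\beta| .
\]
Note that $\eps_u\le e^{c_1|u-x|}\eps_x$. We write $\eps_e$ for the value at the first endpoint of $e$.

\begin{lemma}\label{lem:mean}
Let $\bar H=\E H$. Then $|\E\Gamma_{xy}-(\bar H^{-1})_{xy}|\le C/N$. If $J=J^0$, then $|\E\lambda_x-\lambda_*|\le C/N$. In general,
\begin{equation}\label{e:mean}
\|\Gamma_{xy}-G_{xy}\|\le C(\eps_x+\eps_y),\qquad\|\lambda_x-\lambda_*\|\le C\eps_x .
\end{equation}
\end{lemma}
\begin{proof}
The entries of $\bar H\,\E\Gamma-1$ are $\E\,\Xi_{xy}-\cov(\lambda_x,\Gamma_{xy})$. They are $O(1/N)$ by Lemma~\ref{lem:ibp} and \eqref{e:gap}. The matrix $\bar H\ge\gamma$ is bounded and of nearest neighbour type. Conjugating by exponential weights as above shows that $\bar H^{-1}$ decays exponentially. The first claim follows.

If $J=J^0$, then $\bar\lambda=\E\lambda_x$ is a constant in $[4\beta+\gamma,1+4\beta]$. Since $\Gamma_{xx}=1$, we have $(\bar\lambda-J^0)^{-1}_{xx}=1+O(1/N)$. The map $\lambda\mapsto(\lambda-J^0)^{-1}_{xx}$ has derivative at most $-c$ on the relevant range. So $\bar\lambda=\lambda_*+O(1/N)$ and $\E\Gamma_{xy}=G_{xy}+O(1/N)$.

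For general $J$, compare the means with those for $J^0$ by \eqref{e:local}. The variances are $O(1/N)$ by \eqref{e:gap}. This gives \eqref{e:mean}.
\end{proof}

\begin{lemma}\label{lem:hess}
One has $\big|N^{-1}\p_e\p_{e'}V-K(e,e')\big|\le Ce^{-c|e-e'|}\eps_e$.
\end{lemma}
\begin{proof}
Call a term negligible if it obeys the stated bound. We compare \eqref{e:dV} with \eqref{e:K}. The terms containing $\delta_{ee'}$ agree up to a negligible error, by \eqref{e:mean}. By \eqref{e:gap}, we may replace $j_e$ and $j_{e'}$ in the covariance by $\tr(J^0_e\Gamma)$ and $j:=\tr(J^0_{e'}\Gamma)$. For $e=(x,y)$ and any Hermitian $M$, one has $\tr(J^0_eM)=2\beta\,\Im M_{xy}$. It therefore suffices to show that, up to a negligible error,
\begin{equation}\label{e:goal}
N\cov(\Im\Gamma_{xy},j)=\Im(GJ^0_{e'}G)_{xy}.
\end{equation}

Multiply $H\Gamma=1+\Xi$ by the real matrix $G$ and take imaginary parts:
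\[
\Im\Gamma_{xy}=\sum_uG_{xu}\,\Im\Xi_{uy}-\sum_uG_{xu}\Big[(\lambda_u-\lambda_*)\Im\Gamma_{uy}-\Im((J-J^0)\Gamma)_{uy}\Big].
\]
The bracket depends only on $z_y$ and on the spins within distance $1$ of $u$. By \eqref{e:mean}, its gradient has norm at most $C(\eps_u+\eps_y)$. By \eqref{e:gap} and the decay of $G$, the second sum makes a negligible contribution to \eqref{e:goal}.

For the first sum, apply \eqref{e:ibp} at the site $u$, with $\zeta=iz_y$ and $g=j-\E j$:
\[
2N\cov(\Im\Xi_{uy},j)=\E\<\nabla_uj,iz_y\>-\cov(j,\Im\Gamma_{yu}).
\]
After summation against $G_{xu}$, the last term is negligible by \eqref{e:gap}. The first term vanishes unless $u\in e'$. The Euclidean derivative of $j$ in the direction $\delta z_u=iz_y$ is $2\,\Im(J^0_{e'}\Gamma)_{uy}$. Projecting onto the sphere changes it by $O(|\Im\Gamma_{uy}|)$. By \eqref{e:mean}, for $u\in e'$,
\[
\E\<\nabla_uj,iz_y\>=2\,\Im(J^0_{e'}G)_{uy}+O(\eps_u+\eps_y).
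\]
Summing against $G_{xu}$ gives \eqref{e:goal}.
\end{proof}

We need two consequences, one on the torus and one in a square. For a square $B$, let $W_B$ be the function $V$ obtained by setting $b=\beta$ on the edges joining interior sites of $B$, and $b=0$ on all other edges. By gauge invariance, $W_B$ is a smooth periodic function of the fluxes in $B$. Write $\p_p=\p/\p F_p$ and $\ell=\lceil\log^2N\rceil$.

\begin{lemma}\label{lem:maxwell}
(1) If $b\equiv\beta$, then
\begin{equation}\label{e:current}
\p_eV=N(\dif^*\Pi F)_e+\rho_e,\qquad|\rho_e|\le C\Big(1+N\sum_pe^{-c|p-e|}F_p^2\Big).
\end{equation}
(2) Suppose that $|F|\le2N^{-1/4}$ throughout $B$, and that $p,p'\in B$ are at distance at least $\ell$ from $\p B$. Then
\begin{equation}\label{e:W}
\big|N^{-1}\p_p\p_{p'}W_B-\Pi(p-p')\big|\le CN^{-1/4}e^{-c|p-p'|}.
\end{equation}
\end{lemma}
\begin{proof}
On a square containing $e$, the field $A$ is gauge equivalent to a real field $\tilde A$ in the axial gauge centred at $e$. It satisfies $\dif\tilde A=F$ and $|\tilde A_{e'}|\le\sum_{|p-e|\le|e'-e|+2}|F_p|$.

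(1) Take the square of side $L/2$ centred at $e$, and set $\tilde A=0$ outside it. By \eqref{e:local}, replacing $A$ by $\tilde A$ changes $\p_eV$ by $O(Ne^{-cL})$. Since $V$ is even,
\[
\p_eV(\tilde A)=\int_0^1\sum_{e'}\p_e\p_{e'}V(t\tilde A)\,\tilde A_{e'}\,\dif t .
\]
Put $f=\sum_pe^{-c|p-e|}|F_p|$, with $c$ small. By Lemma~\ref{lem:hess}, the integral equals $N(K\tilde A)_e+O(N(N^{-1/2}+f)f)$. Now use $K=\dif^*\Pi\dif$, $\sqrt Nf\le1+Nf^2$ and the Cauchy--Schwarz inequality.

(2) One can vary $F_p$ alone by varying $A$ along the edges that cross a straight dual ray from $p$ to $\p B$. Choose the rays from $p$ and $p'$ parallel to an axis along which these plaquettes are furthest apart, and pointing away from each other. For edges $e,e'$ crossing the two rays,
\[
|e-e'|\ge c\big(|p-p'|+|e-p|+|e'-p'|\big)-C .
\]
Now $\p_p\p_{p'}W_B$ is the signed sum of $\p_e\p_{e'}W_B$ over the two rays. Likewise $\Pi(p-p')$ is the signed sum of $K(e,e')$ over the two rays continued to infinity. The Hessian is gauge invariant, so for each $e$ we may use the axial gauge centred at $e$. In that gauge $\eps_e\le CN^{-1/4}+Ce^{-c\,\mathrm{dist}(e,\p B)}$. Summing Lemma~\ref{lem:hess} over the rays gives \eqref{e:W}, because $e^{-c\ell}\le N^{-1/4}$.
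\end{proof}

\subsection{Bounds on the flux}

From now on $b\equiv\beta$ in $V$, and $\E$ and $\P$ refer again to $\mu$.

\begin{lemma}\label{lem:small}
There is $a>0$ such that, for every set $\cA$ of plaquettes and all real $t_p$ with $|t_p|\le t\le1$,
\begin{equation}\label{e:small}
\E\exp\Big(aN\sum_{p\in\cA}F_p^2\Big)\le C^{|\cA|},\qquad
\E\exp\Big(\sum_{p\in\cA}t_pF_p\Big)\le e^{Ct|\cA|/N}.
\end{equation}
\end{lemma}
\begin{proof}
{\bf Step 1. A diamagnetic bound.}
For $\lambda\in\R^\Lambda$ with $\mathrm{diag}(\lambda)>J$, put
\[
\Psi_J(\lambda)=\sum_x(\lambda_x-1)-\log\det(\mathrm{diag}(\lambda)-J).
\]
This function is convex. Let $\bar\lambda(u)$ be the mean of $\lambda$ under $\mu_{uJ}$, for $0\le u\le1$. By \eqref{e:gap}, $|\bar\lambda_x'(u)|\le C$. By Lemma~\ref{lem:mean}, the partial derivatives of $\Psi_{uJ}$ at $\bar\lambda(u)$ are $1-(\bar H^{-1})_{xx}=O(1/N)$. Hence
\[
\frac{\dif}{\dif u}\Psi_{uJ}(\bar\lambda(u))=\tr(J\bar H^{-1})+O(L^2/N)=\tr(J\,\E_{uJ}\Gamma)+O(L^2/N).
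\]
Integrating from $0$ to $1$ gives $-V(A)=N\Psi_J(\bar\lambda(1))+O(L^2)$. By convexity and the bound on the partial derivatives, $\Psi_J(\bar\lambda(1))\le\Psi_J(\lambda_*)+CL^2/N$. For $J=J^0$ this is an equality up to $O(L^2/N)$, again by Lemma~\ref{lem:mean}. Keeping only the plaquette loops in \eqref{e:logdet}, we obtain for some $a>0$
\begin{equation}\label{e:dia}
V(A)-V(0)\ge2aN\sum_pF_p^2-CL^2 .
\end{equation}

{\bf Step 2. The first bound.}
Under $\dif A$, any $L^2-1$ of the fluxes are independent and uniform. So \eqref{e:dia} gives
\[
\int e^{aN\sum F_p^2}\,e^{V(0)-V(A)}\dif A\le C^{L^2}N^{-(L^2-1)/2}.
\]
Let $M=\lceil\sqrt N\rceil$. On the cube $\{|A_e|<\pi/M\text{ for all }e\}$ we have $V(A)\le V(0)+CL^2$, by \eqref{e:hessbound} and evenness. The cube has measure $M^{-2L^2}$. Gauge transformations with values in $\frac{2\pi}M\Z$ produce $M^{L^2-1}$ disjoint copies of it. Hence
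\[
\int e^{V(0)-V(A)}\dif A\ge C^{-L^2}M^{-L^2-1}.
\]
Since $L\ge N$, dividing the two bounds proves the first inequality in \eqref{e:small} when $\cA$ is the whole torus. The general case follows from \eqref{e:chess}.

{\bf Step 3. The second bound.}
Let $\varsigma_p=\pm1$ be the checkerboard sign. There is an edge field $\mathsf a$ with $|\mathsf a_e|\le\frac12$ and $\dif\mathsf a=\varsigma$. Also $\Pi\varsigma=\widehat\Pi(\pi,\pi)\varsigma$. Put $h=-2/(N\widehat\Pi(\pi,\pi))$. By \eqref{e:current} and \eqref{e:hessbound},
\[
V(A)-V(A+h\mathsf a)\ge2\<\varsigma,F\>-C\sum_pF_p^2-CL^2/N .
\]
The exponential of the left side has mean $1$. By the Cauchy--Schwarz inequality, and then by Jensen's inequality and Step 2,
\[
\E e^{\<\varsigma,F\>}\le e^{CL^2/N}\big(\E e^{C\sum F_p^2}\big)^{1/2}\le e^{C'L^2/N}.
\]
By Jensen's inequality and CP, $\E e^{t\<\varsigma,F\>}\le e^{C'|t|L^2/N}$ for $|t|\le1$. By \eqref{e:Theta}, the product of all reflections of $e^{t_pF_p}$ is $e^{\pm t_p\<\varsigma,F\>}$. So \eqref{e:chess} finishes the proof.
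\end{proof}

\begin{proposition}\label{pr:lower}
For every $q\in\R$,
\[
\liminf_{N\to\infty}\ \inf_{L\ge N}\ \frac N{L^2}\log Z_L(2\pi q)\ge-\frac{q^2}{2\Pi_0}.
\]
\end{proposition}
\begin{proof}
Take any sequence with $N\to\infty$ and $L\ge N$. By \eqref{e:small}, $\E|F_p|^k\le C_kN^{-k/2}$. Along a subsequence, $N\E F_0F_p$ converges for every $p$, to a bounded function $u(p)$.

Integration by parts under $\nu$ gives $\E[\p_eV\sin F_0]=(\dif^*\delta_0)_e\,\E\cos F_0$. Insert \eqref{e:current}. The term $\rho_e$ contributes $O(N^{-1/2})$, so in the limit $\dif^*(\Pi u-\delta_0)=0$. Thus $\Pi u-\delta_0$ is a constant $c_0$. By Lemma~\ref{lem:Pi} and Wiener's lemma, $\Pi^{-1}$ has a summable kernel, and
\[
u=\Pi^{-1}\delta_0+c_0/\Pi_0 .
\]
Reflection positivity and \eqref{e:Theta} give $u((2k+1,0))\le0$ for all $k\geq 0$. Letting $k\to\infty$, we find $c_0\le0$.

For a fixed $r\times r$ square $\cA$, it follows that $\lim N\E\Phi_\cA^2\le\<1_\cA,\Pi^{-1}1_\cA\>$. By \eqref{e:chessq} with $\theta=0$,
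\[
Z_L(2\pi q)^{r^2/L^2}\ge\E\cos(q\Phi_\cA)\ge1-\tfrac12q^2\,\E\Phi_\cA^2 .
\]
Finally, $r^{-2}\<1_\cA,\Pi^{-1}1_\cA\>\to1/\Pi_0$ as $r\to\infty$.
\end{proof}

\section{The block estimate and theta dependence}\label{sec:block}

Fix $s\ge2$, and let $R$ be the least even integer not smaller than $s\sqrt{N\Pi_0}$. From now on $L\to\infty$ along the factorials. Tile $\Lambda$ by $R\times R$ \emph{blocks}. A \emph{domino} is the union of two adjacent blocks. We use the four tilings by horizontal or vertical dominoes arranged in a rectangular array. Each has $n_L=L^2/(2R^2)$ tiles, and each pair of adjacent blocks is a tile in one of them.

The \emph{core} of a block $B$ is the set of its plaquettes at distance at least $3\ell$ from $\p B$. Let $h_B$ be the uniform probability vector on the core, and define
\[
Y_B=s^2\sum_ph_B(p)\,\p_pW_B .
\]
This is a function of the fluxes in $B$, and $\Theta Y_B=-Y_{rB}$. Suppose that $|F|\le2N^{-1/4}$ in $B$. Then \eqref{e:W} and $\widehat\Pi(0)=\Pi_0$ show that the second derivative of $W_B$ in the direction $h_B$ is $N\Pi_0R^{-2}(1+o(1))=s^{-2}+o(1)$. Consequently, for fixed $t\in\R$, as $N\to\infty$,
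\begin{equation}\label{e:LAN}
\begin{aligned}
W_B(F+th_B)-W_B(F)&=\frac{(Y_B+t)^2-Y_B^2}{2s^2}+o(1),\\
Y_B(F+th_B)&=Y_B+t+o(1),
\end{aligned}
\end{equation}
uniformly over fluxes with $|F|\le N^{-1/4}$ in $B$.

Let $\mathcal F$ be the set of finite real linear combinations of the functions $y\mapsto e^{i\alpha y}$, $\alpha\in\R$. For $f\in\mathcal F$ we have $\Theta f(Y_B)=f(Y_{rB})$. We put
\[
\hat f(u)=\frac1{s\sqrt{2\pi}}\int f(y)\,e^{iuy-y^2/(2s^2)}\dif y .
\]
For example, $\hat1(u)=e^{-u^2s^2/2}$.

\begin{proposition}\label{pr:block}
On a domino $B\cup B'$, consider a finite sum
\[
X=\sum_\alpha f_\alpha(Y_B)\,f'_\alpha(Y_{B'})\,e^{i\eta_\alpha\Phi_B+i\eta'_\alpha\Phi_{B'}},
\]
where $f_\alpha,f'_\alpha\in\mathcal F$ and $\eta_\alpha,\eta_\alpha'\in\R$ do not depend on $N$. Put $b(k)=\sum_\alpha|\hat f_\alpha(\eta_\alpha+k)\,\hat f'_\alpha(\eta'_\alpha+k)|$. Then
\[
\limsup_{N\to\infty}\ \limsup_{L\to\infty}\Big(\E\prod_\cD X^\cD\Big)^{1/n_L}\le\sup_{k\in\Z}b(k),
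\]
where the product is over the tiling containing $B\cup B'$.
\end{proposition}

\begin{proof}
By symmetry we may take the dominoes horizontal. Fix $n\ge1$, and group them into rectangles $\cR$, each a row of $2n$ blocks. Condition on all the spins and links on the boundaries of these rectangles. The rectangles are then independent.

In Steps 1--3 we consider one rectangle $\cR=B_1\cup\dots\cup B_{2n}$, and write $\E'$, $\P'$ for its conditional law. The links inside $\cR$ have density proportional to $e^{-V_\cR}$. Here $V_\cR$ is defined like $V$, with $D$ the interior of $\cR$ and the boundary spins fixed. Write $Y=(Y_{B_j})_j$ and $\Phi=(\Phi_{B_j})_j$. Let $X_\cR=\prod_{\cD\subset\cR}X^\cD$, and let $\cG_\cR$ be the event that $|F|\le\frac12N^{-1/4}$ throughout $\cR$.

\medskip
{\bf Step 1. Inserting flux.}
Let $\mathbb K=\{t\in\R^{2n}:\sum_jt_j\in2\pi\Z\}$, and fix $t\in\mathbb K$. Pick a plaquette $p_0$ in one of the cores. The function $\sum_jt_jh_{B_j}-(\sum_jt_j)\delta_{p_0}$ has sum zero. So it equals $\dif\mathsf a$ for a real edge field $\mathsf a$ supported at distance at least $2\ell$ from $\p\cR$. The shift $A\mapsto A+\mathsf a$ preserves $\dif A$ and the boundary data. Modulo $2\pi$, it adds $t_jh_{B_j}$ to the flux in $B_j$. We claim that, uniformly in $A$ and in the boundary data,
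\begin{equation}\label{e:split}
V_\cR(A+\mathsf a)-V_\cR(A)=\sum_j\big[W_{B_j}(F+t_jh_{B_j})-W_{B_j}(F)\big]+o(1).
\end{equation}

To see this, multiply $J$ by $u\in[0,1]$ on every edge that touches the boundary of a block. At $u=0$, \eqref{e:split} holds with no error. The derivative of $V_\cR$ in $u$ is $-N$ times a sum, over these $O(nR)$ edges $e=(x,y)$, of the mean of the gauge invariant quantity $2\beta\,\Re(e^{iA_e}z_x^*z_y)$. Consider the square of side $\ell/2$ centred at such an edge. It meets no core.
\begin{itemize}
\item If $\mathrm{dist}(e,\p\cR)\le\ell$, then $\mathsf a$ vanishes on the square.
\item Otherwise the square lies in $D$, and $\dif\mathsf a=0$ on it. So a gauge transformation supported in $D$ removes $\mathsf a$ there.
\end{itemize}
In both cases \eqref{e:local} shows that the means for $A+\mathsf a$ and for $A$ differ by $O(e^{-c\ell})$. The total error is $O(nRNe^{-c\ell})=o(1)$, which proves \eqref{e:split}.

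\medskip
{\bf Step 2. Limit laws.}
Take any sequence of boundary data with $N\to\infty$ and $\P'(\cG_\cR^c)\to0$. For bounded $g$,
\begin{equation}\label{e:shift}
\E'g(A)=\E'\big[g(A+\mathsf a)\,e^{V_\cR(A)-V_\cR(A+\mathsf a)}\big].
\end{equation}
Let $\cG^+$ be the event that $|F|\le N^{-1/4}$ throughout $\cR$. The complement of $\cG^+$ contributes at most
\[
\|g\|_\infty\,\P'(A-\mathsf a\notin\cG^+)\le\|g\|_\infty\,\P'(\cG_\cR^c)
\]
to the right side of \eqref{e:shift}. On $\cG^+$ the shift sends $\Phi$ to $\Phi+t$, and both \eqref{e:LAN} and \eqref{e:split} apply.

First take $g=1$, and let $t$ be $\pm2\pi$ times a coordinate vector. Then $\E'[e^{\mp2\pi Y_j/s^2};\cG^+]$ stays bounded, so $Y$ is tight. Pass to a subsequence along which the law of $Y$ converges weakly to a probability measure $P$. For each of the finitely many $\eta\in\R^{2n}$ that occur in $X_\cR$, we may also assume that the complex measure $\E'[e^{i\eta\cdot\Phi};Y\in\cdot\,]$ converges weakly to some $P_\eta$. Clearly $|P_\eta|\le P$.

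Next take $g=f(Y)e^{i\eta\cdot\Phi}$ in \eqref{e:shift}, with $f$ continuous and compactly supported. In the limit,
\[
\int f\,\dif P_\eta=e^{i\eta\cdot t}\int f(y+t)\,e^{-(|y+t|^2-|y|^2)/(2s^2)}P_\eta(\dif y),\qquad t\in\mathbb K .
\]
This says that $e^{|y|^2/(2s^2)-i\eta\cdot y}P_\eta(\dif y)$ is invariant under translation by $\mathbb K$. The same is true of $e^{|y|^2/(2s^2)}P(\dif y)$.

\medskip
{\bf Step 3. Poisson summation.}
A $\mathbb K$-invariant Radon measure on $\R^{2n}$ is a mixture of Haar measures on the cosets of $\mathbb K$. Since $|P_\eta|\le P$, the mixing measure for $P_\eta$ is dominated in absolute value by the one for $P$. As $P$ has mass $1$, for $f_1,\dots,f_{2n}\in\mathcal F$ we get
\[
\Big|\int\prod_jf_j(y_j)\,P_\eta(\dif y)\Big|\le\sup_{y_0}
\frac{\big|\int_{y_0+\mathbb K}\prod_jf_j(y_j)\,e^{i\eta\cdot y-|y|^2/(2s^2)}\big|}{\int_{y_0+\mathbb K}e^{-|y|^2/(2s^2)}}
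\le\frac{\sum_{k\in\Z}\prod_j|\hat f_j(\eta_j+k)|}{1-2\sum_{k\ge1}e^{-nk^2s^2}} .
\]
The last step is Poisson summation in the variable $\sum_jy_j$, applied to the numerator and to the denominator. Each $X^\cD$ is given by the same formula as $X$, possibly with the two blocks exchanged. Expanding the product $X_\cR$ and summing over its terms, we find
\[
\limsup|\E'X_\cR|\le b_n:=2\sum_kb(k)^n .
\]

The sequence of boundary data was arbitrary. So for each $\eps>0$ there is $\delta>0$ such that, for $N$ large, $\P'(\cG_\cR^c)\le\delta$ implies $|\E'X_\cR|\le b_n+\eps$. Hence, for all boundary data,
\begin{equation}\label{e:rect}
|\E'X_\cR|\le b_n+\eps+\delta^{-1}\|X\|_\infty^n\,\P'(\cG_\cR^c).
\end{equation}

\medskip
{\bf Step 4. Averaging over the boundary data.}
By \eqref{e:small} and a union bound, the probability that $\cG_\cR$ fails for each of $k$ given rectangles is at most $(CnR^2e^{-a\sqrt N/4})^k$. Multiply \eqref{e:rect} over all the rectangles, expand the product, and use conditional independence. Since $\|X\|_\infty$ is bounded uniformly in $N$, this gives
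\[
\E\prod_\cD X^\cD\le\big(b_n+\eps+o(1)\big)^{n_L/n},
\]
uniformly in $L$. Let $N\to\infty$, then $\eps\to0$, and finally $n\to\infty$. Since $b(k)$ is summable, $b_n^{1/n}\to\sup_kb(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1} and Corollary~\ref{cor:area}]
By periodicity we may assume that $\theta=2\pi q$ with $|q|\le\frac12$. Proposition~\ref{pr:lower} gives $\limsup_NN\cE_N(\theta)\le q^2/(2\Pi_0)$. Now apply Proposition~\ref{pr:block} to $X=e^{iq(\Phi_B+\Phi_{B'})}$, for which $b(k)=e^{-(q+k)^2s^2}$. We obtain $\liminf_N2R^2\cE_N(\theta)\ge q^2s^2$. Since $R^2\sim s^2N\Pi_0$, the two bounds agree, and $q^2/(2\Pi_0)=\chi\theta^2/2$. The corollary follows from \eqref{e:chessq} with $\theta=0$.
\end{proof}

\section{The transition at $\theta=\pi$}\label{sec:pi}

We will choose $s$ large depending on $\beta$, and then $N$ large. The constants $C$ do not depend on $s$; the constants $C_s$ may. Neither depends on $N$ or $L$. We write $o(1)$ for a quantity that vanishes when $L\to\infty$ and then $N\to\infty$.

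By Proposition~\ref{pr:lower},
\begin{equation}\label{e:Zpi}
Z_L(\pi)^{1/n_L}\ge e^{-s^2/4}-o(1).
\end{equation}
In particular $\<\cdot\>$ is well defined and $\cE_N(\pi)<\infty$. By \eqref{e:Theta}, $\<\cdot\>$ is reflection positive. It is also CP-invariant, because $e^{i\pi Q}=e^{-i\pi Q}$. For a function $X$ of a domino, define
\[
\|X\|_\pi=\Big\<\prod_\cD X^\cD\Big\>^{1/n_L}.
\]
Then $\|1\|_\pi=1$. Applying \eqref{e:chess} to the functions $X_\cD e^{i\Phi_\cD/2}$ gives, for each domino tiling,
\begin{equation}\label{e:chesspi}
\Big|\Big\<\prod_\cD X_\cD\Big\>\Big|\le\prod_\cD\|X_\cD\|_\pi .
\end{equation}

We first record a crude bound. Use the second inequality in \eqref{e:small} with $t=s^{-2}$, and note that $R^2\le Cs^2N$. This gives $\E\prod_Be^{|\Phi_B|/s^2}\le C^{n_L}$. Together with \eqref{e:Zpi}, for any constant $M$ and any function $X$ of $B\cup B'$,
\begin{equation}\label{e:crude}
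|X|\le Me^{(|\Phi_B|+|\Phi_{B'}|)/s^2}\quad\Longrightarrow\quad\|X\|_\pi\le CMe^{s^2/4}.
\end{equation}

\subsection{An order parameter}

Define
\[
\sigma(y)=-i\,\frac{e^{1/(2s^2)}}{\sinh\frac12}\,\sin(y/s^2),\qquad
\sigma_B=\sigma(Y_B),\qquad P_B^\pm=\tfrac12(1\pm\sigma_B),\qquad O_B=i\Phi_B .
\]
Then $\sigma\in\mathcal F$, $|\sigma|\le3$, $\Theta\sigma_B=\sigma_{rB}$ and $\Theta O_B=O_{rB}$. A Gaussian integral gives
\[
\hat\sigma(u)=e^{-u^2s^2/2}\,\frac{\sinh u}{\sinh\frac12}.
\]
At $\theta=\pi$, the branch $k$ of Proposition~\ref{pr:block} corresponds to $u=k+\frac12$. So $\sigma_B$ acts as $\pm1$ on the two dominant branches $u=\pm\frac12$.

\begin{lemma}\label{lem:norms}
Let $B\cup B'$ be a domino, and let $N$ and then $L$ be large.

(1) One has $\|P_B^+P_{B'}^-\|_\pi\le\eps_s:=2e^{3-2s^2}$. The norms of $P_B^\pm$ and of $P^\pm_BP^\pm_{B'}$ are at most $2$.

(2) One has $\Re\<O_B\sigma_{B'}\>\le-s^2/4$.
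\end{lemma}
\begin{proof}
We apply Proposition~\ref{pr:block} to the function in question multiplied by $e^{i(\Phi_B+\Phi_{B'})/2}$, and divide by \eqref{e:Zpi}. Put $f_\pm=\frac12(1\pm\sigma)$.

(1) At $u=\pm\frac12$, one of $\hat f_+(u),\hat f_-(u)$ is $0$ and the other is $\hat1(u)=e^{-s^2/8}$. So these two branches give $0$ for $P^+_BP^-_{B'}$, and at most $1$ in the other cases. For $|u|\ge\frac32$ we have $|\hat f_\pm(u)|\le e^{|u|-u^2s^2/2}$. These branches give at most
\[
e^{2|u|-(u^2-1/4)s^2}\le e^{3-2s^2}.
\]

(2) For $0<\eta\le s^{-2}$ let
\[
X_\eta=e^{i\eta\Phi_B}P_{B'}^++e^{-i\eta\Phi_B}P_{B'}^-=\cos(\eta\Phi_B)+i\sin(\eta\Phi_B)\,\sigma_{B'} .
\]
Each of the branches $u=\pm\frac12$ gives
\[
e^{s^2/4}\,\hat1(\tfrac12+\eta)\,\hat1(\tfrac12)\le e^{-\eta s^2/2}.
\]
Every other branch gives at most $2e^{3-2s^2}\le e^{-1/2}\le e^{-\eta s^2/2}$. Therefore
\[
|\<X_\eta\>|\le\|X_\eta\|_\pi\le e^{-\eta s^2/2}+o(1)\le1-\tfrac38\eta s^2+o(1).
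\]
On the other hand, $|X_\eta-1-\eta O_B\sigma_{B'}|\le C\eta^2\Phi_B^2$. By \eqref{e:crude}, this remainder contributes at most $C_s\eta^2$ to $\<X_\eta\>$. Hence
\[
\Re\<O_B\sigma_{B'}\>\le-\tfrac38s^2+C_s\eta+o(1)/\eta .
\]
Fix $\eta$ so small that $C_s\eta\le s^2/16$, and then take $N$ large.
\end{proof}

\subsection{A Peierls argument for complex weights}

The weights are not positive, so we cannot bound an event by a union of contour events. We use an exact expansion instead.

\begin{lemma}\label{lem:peierls}
If $s$ is large enough, then for $N$ and then $L$ large, and for any two distinct blocks $B_0,B_2$ in the same row,
\[
\Re\<O_{B_0}\sigma_{B_2}\>\le-s^2/8 .
\]
\end{lemma}
\begin{proof}
Let $B_1$ be the right neighbour of $B_0$. By Lemma~\ref{lem:norms}(2), it suffices to bound $|\<O_{B_0}(\sigma_{B_1}-\sigma_{B_2})\>|$ by $s^2/8$ when $B_2\ne B_1$. On label configurations $\tau=(\tau_B)$, $\tau_B=\pm1$, define the complex measure
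\[
\mathsf M(\tau)=\Big\<O_{B_0}\prod_BP_B^{\tau_B}\Big\> .
\]
Since $P^+_B+P^-_B=1$, the mass of a cylinder set based on a set $S$ of blocks is given by the same formula, with the product restricted to $S$. We must bound the integral of $\tau_{B_1}-\tau_{B_2}$ against $\mathsf M$.

\medskip
{\bf Step 1. Expansion in contours.}
Consider the block sides which separate opposite labels. The connected components of this set are the \emph{contours} of $\tau$. Each is a connected subgraph of the block grid with all degrees even. Call such a subgraph $\mathfrak c$ \emph{odd} if it crosses an odd number of times the segment that runs rightwards from the centre of $B_1$ to the centre of $B_2$. Let $1_{\mathfrak c}$ be the indicator that $\mathfrak c$ is a contour of $\tau$. Then $\tau_{B_1}\tau_{B_2}=\prod_{\mathfrak c\text{ odd}}(1-2\cdot1_{\mathfrak c})$, and so
\begin{equation}\label{e:expand}
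\tau_{B_1}-\tau_{B_2}=-\sum_{\mathfrak C\ne\emptyset}(-2)^{|\mathfrak C|}\,\tau_{B_1}\prod_{\mathfrak c\in\mathfrak C}1_{\mathfrak c}.
\end{equation}
The sum is over families $\mathfrak C$ of vertex-disjoint odd subgraphs.

An odd subgraph with $k$ sides passes within $Ck$ blocks of $B_1$ or $B_2$. Indeed, this is trivial if $k\ge L/R$. Otherwise the subgraph is contractible and encloses one of the two blocks. So there are at most $C^k$ such subgraphs, and at most $C^n$ families with $n$ sides in total.

\medskip
{\bf Step 2. The weight of a family.}
Fix $\mathfrak C$ with $n$ sides. The function $\tau_{B_1}\prod_{\mathfrak c}1_{\mathfrak c}$ depends only on the labels of $B_1$ and of the blocks touching a vertex of $\mathfrak C$. There are at most $4n+1$ such blocks. The function is thus a signed sum of at most $2^{4n+1}$ indicators of cylinder sets. In each of these, the $n$ pairs of blocks adjacent across the sides of $\mathfrak C$ carry opposite labels.

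The boundary of $B_0$ is not odd. So at least $\max(n-4,1)\ge n/5$ of these pairs do not contain $B_0$. One of the four domino tilings has at least $\lceil n/20\rceil$ of them as tiles. Apply \eqref{e:chesspi} for that tiling.
\begin{itemize}
\item By \eqref{e:crude}, the tile containing $B_0$ has norm at most $Cs^2e^{s^2/4}$.
\item By Lemma~\ref{lem:norms}(1), at least $\lceil n/20\rceil$ other tiles have norm at most $\eps_s<1$.
\item At most $4n+1$ further tiles carry a nontrivial factor, and each has norm at most $2$.
\end{itemize}

Summing \eqref{e:expand}, we get for $s$ large
\[
|\<O_{B_0}(\sigma_{B_1}-\sigma_{B_2})\>|\le Cs^2e^{s^2/4}\sum_{n\ge1}C^n\eps_s^{\lceil n/20\rceil}\le C's^2e^{-7s^2/4}\le s^2/8 . \qedhere
\]
\end{proof}

\subsection{Long range order and the kink}

\begin{proof}[Proof of Theorem~\ref{main2}]
Fix $s$ as in Lemma~\ref{lem:peierls}. All constants now depend only on $\beta$.

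\medskip
{\bf Step 1. Proof of (2).}
CP invariance gives $\<O_B\>=0$. Let $B\ne B'$ lie in one row. Since $R$ is even, some reflection $r$ in lattice lines maps $B$ to $B'$, and the two blocks lie in opposite halves of $\Lambda$. The Cauchy--Schwarz inequality for the positive form $\<X\,\Theta X'\>$ gives
\[
|\<O_B\sigma_{B'}\>|^2\le\<O_BO_{B'}\>\,\<\sigma_B\sigma_{B'}\> ,
\]
and both factors on the right are nonnegative. Write $\sigma=P^+-P^-$. Then \eqref{e:chesspi} and Lemma~\ref{lem:norms}(1) give $\<\sigma_B\sigma_{B'}\>\le16$. By Lemma~\ref{lem:peierls},
\begin{equation}\label{e:LRO}
\<O_BO_{B'}\>\ge c_0:=2^{-10}s^4 .
\end{equation}

\medskip
{\bf Step 2. Proof of (1).}
Let $\kappa>0$ be a small constant, let $0<|\delta|\le\kappa$, and put $n=\lfloor\kappa/|\delta|\rfloor$. Let $\cA$ be the union of $n$ consecutive blocks in a row. Put $U_B=e^{i\delta\Phi_B}-1$, so that
\[
\<e^{i\delta\Phi_\cA}\>=\sum_S\Big\<\prod_{B\in S}U_B\Big\>,
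\]
with $S$ ranging over the sets of blocks of $\cA$. We have $|U_B|\le|\delta\Phi_B|$ and $|U_B-\delta O_B|\le\delta^2\Phi_B^2$. By \eqref{e:chesspi} and \eqref{e:crude},
\[
\Big|\Big\<\prod_{B\in S}U_B\Big\>\Big|\le(C_s|\delta|)^{|S|},\qquad
|\<U_B\>|\le C_s\delta^2,\qquad
\big|\<U_BU_{B'}\>-\delta^2\<O_BO_{B'}\>\big|\le C_s|\delta|^3 .
\]
The middle bound uses $\<O_B\>=0$. Together with \eqref{e:LRO}, these bounds give
\[
\Re\<e^{i\delta\Phi_\cA}\>\ge1+c_0\binom n2\delta^2-C_s\big(n\delta^2+n^2|\delta|^3+\kappa^3\big)\ge1+\tfrac14c_0\kappa^2 ,
\]
provided that $\kappa$ is small and then $|\delta|\le\delta_0$. Both $\kappa$ and $\delta_0$ depend only on $\beta$.

On the other hand, \eqref{e:chessq} gives
\[
|\<e^{i\delta\Phi_\cA}\>|\le\big(Z_L(\pi+2\pi\delta)/Z_L(\pi)\big)^{nR^2/L^2}.
\]
Letting $L\to\infty$, we conclude that
\[
\cE_N(\pi)-\cE_N(\pi+2\pi\delta)\ge\frac{\log(1+c_0\kappa^2/4)}{nR^2}\ge\frac{c|\delta|}N .
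\]
This is (1), with $t=2\pi\delta$.
\end{proof}

\end{document}
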